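\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,eucal,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dc}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Vp}{\overline{V}_{\!+}}
\newcommand{\Es}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\Vert #1\Vert}

\theoremstyle{plain}
\newtheorem{df}{Definition}[section]
\newtheorem{teo}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{cor}[df]{Corollary}
\newtheorem{lemma}[df]{Lemma}
\theoremstyle{definition}
\newtheorem{oss}[df]{Remark}

\title{Finite statistics in quantum field theories\\ with a stress-energy tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that infinite statistics does not occur in a Haag dual net over
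Minkowski space of dimension $d\geq3$ whose translations are generated by a
local stress-energy tensor. Every representation satisfying the
Doplicher-Haag-Roberts selection criterion is a direct sum of irreducible
representations with finite statistics. Massless particles are allowed, and
nothing is assumed about the covariance, the spectrum or the particle content
of the representation. The only quantitative hypothesis concerns the vacuum
two-point function of the tensor: it suffices that its infrared dimension
exceed $(d+2)/2$, the canonical value being $d$.
\end{abstract}

\section{Introduction}

The theory of superselection sectors derives the properties of charges from
the local observables. In Minkowski space, Doplicher, Haag and Roberts
\cite{DHR1,DHR2} attached to each sharply localized sector a statistics
parameter $\lambda\in\{0,\pm1,\pm\frac12,\pm\frac13,\ldots\}$. If
$\lambda\neq0$ the sector is said to have \emph{finite statistics}. It then has
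a conjugate, and it corresponds to an irreducible representation of a compact
gauge group \cite{DR}. The extension of this analysis to globally hyperbolic
spacetimes was begun in \cite{GLRV,Rob}. Punctured Haag duality, studied in
\cite{Ru1}, made it possible to classify statistics and to construct
conjugates there \cite{Ru2}, and the resulting structure is locally covariant
\cite{BR}. In all these works the conjugates and the gauge group are obtained
only after the sectors with $\lambda=0$ have been discarded.

Whether anything is lost in this way is a question that goes back to
\cite{DHR1}. In two dimensions sectors with infinite statistics do exist, even
in models with a stress-energy tensor \cite{Fre2,Car}; see \cite{BCL} for their
general theory. In four dimensions they have been excluded for massive
particles, by Fredenhagen \cite{Fre1} and by Buchholz and Fredenhagen
\cite{BF}. Those arguments rest on an isolated mass shell. To our knowledge no
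general result has been published for theories with massless excitations; see
the surveys \cite{Dop,BF2}.

A lesson of \cite{Ru1} is that locally covariant theories are more rigid than
general Haag-Kastler nets. One of their features is a conserved stress-energy
tensor, which describes the response to a change of the metric \cite{BFV}. We
take the existence of such a tensor as our starting point. We consider a Haag
dual net in the vacuum representation, in dimension $d\geq3$, with a conserved
local field $T_{\mu\nu}$ that generates the translations and obeys a weak
infrared bound (Definition \ref{df:T}). The main result is the following
(Theorem \ref{teo:main}):
\begin{quote}
\emph{Every localizable representation is a direct sum of irreducible
representations with finite statistics.}
\end{quote}
Thus there are neither sectors with infinite statistics nor continuous
superpositions of sectors, and the gauge group of \cite{DR} accounts for all
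localizable charges. We use no mass gap, no particle interpretation, no phase
space condition and no Lorentz or conformal symmetry.

The idea of the proof is as follows. A left inverse of a localized morphism
$\rho$ is obtained by sending its charge to spacelike infinity, that is, as a
limit point of the maps $A\mapsto z(y)^*Az(y)$, where $z(y)$ transports the
charge by $y$. Such a limit point may be singular on the local algebras, and
this is what has to be ruled out. The stress-energy tensor lets us move the
charge by means of an \emph{observable} $Q$, the momentum contained in a ball
of radius comparable to $|y|$ around the charge (Proposition
\ref{prop:transport}). Hence the derivative of $\omega(z(y)^*Az(y))$ with
respect to $y$ is a scalar product of two vectors in the vacuum sector. The
first is $Q\Omega$, whose energy is of order $1/|y|$. The second is
$z(y)^*Az(y)\Omega$. This vector is created by an operator which behaves as if
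it were localized in two regions of \emph{fixed} size. Locality and the
spectrum condition then force its low-energy part to be small, uniformly in
$y$ and $A$ (Lemmas \ref{lem:IR} and \ref{lem:bilocal}). For $d\geq3$ the
derivative turns out to be integrable. The limit therefore exists in norm and
is locally normal (Proposition \ref{prop:limit}), and a Reeh-Schlieder argument
shows that $\lambda\neq0$.

Several ingredients have precedents. Convergence of the charge transfer is also
the central point in the massive case \cite{Fre1,BF}. The last step is a
variant of the observation in \cite{DHR2} that a left inverse leading to a
positive energy representation entails finite statistics. Cocycles of the form
$\rho(W)W^*$ appear for diffeomorphism covariant chiral nets in \cite{DFK}.
Lemma \ref{lem:IR} is a sum rule of the kind used for cluster estimates and for
Goldstone's theorem \cite{AHR,KRS,Buc}. What is new is the use of the
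stress-energy tensor to turn the charge transfer into a vacuum estimate for
bilocal operators. We do not know whether the tensor can be replaced by
Poincar\'e covariance of the sector. We make no claim about curved spacetimes,
since the spectrum condition is essential to the argument.

\section{Preliminaries on nets and sectors}
\label{sec:prel}

We fix the notation and state the results of \cite{DHR1,DHR2} that will be
used.\\[3pt]
\textbf{Minkowski space} The dimension is $d=1+s$ with $s\geq2$. We write
$x=(x^0,\vec x)$ and $px=p^0x^0-\vec p\cdot\vec x$. The standard basis is
$e_0,\ldots,e_s$, and $\Vp$ is the closed forward light cone. The causal
complement of $\dc$ is $\dc'$, and $\perp$ denotes spacelike separation. Put
\[
\dc_r(x)=\{x'\ |\ |x'^0-x^0|+|\vec x'-\vec x|<r\},\qquad \dc_r=\dc_r(0).
\]
Then $\dc_r(x)\perp\dc_{r'}(x')$ whenever
$|\vec x-\vec x'|\geq r+r'+|x^0-x'^0|$.\\[3pt]
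\textbf{The net} Let $\dc\mapsto\A(\dc)$ be an inclusion preserving map from
the double cones to von Neumann algebras on a Hilbert space $\Hil$. Elements of
these algebras are called \emph{local}. The $\mathrm{C}^*$-algebra they
generate is $\A$, and $\A(\dc')$ is the $\mathrm{C}^*$-algebra generated by the
$\A(\dc_1)$ with $\dc_1\subset\dc'$. We make the usual assumptions.
\begin{itemize}
\item[(A1)] \emph{Vacuum.} There is a continuous unitary representation
$U(x)=\int e^{ipx}\,d\Es(p)$ of $\R^d$ with spectrum in $\Vp$, such that
$\al_x=\mathrm{Ad}\,U(x)$ maps $\A(\dc)$ onto $\A(\dc+x)$. Up to a phase there
is a unique invariant unit vector $\Omega$, and it is cyclic for $\A$.
\item[(A2)] \emph{Haag duality.} $\A(\dc)=\A(\dc')'$ for each double cone $\dc$.
\item[(A3)] \emph{Property B.} If $\overline{\dc}\subset\dc_1$, every nonzero
projection of $\A(\dc)$ is the range projection of an isometry of $\A(\dc_1)$.
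\end{itemize}
Property B follows from (A1), locality and weak additivity \cite{Bor}. We write
$\omega=\langle\Omega,\cdot\,\Omega\rangle$. The algebra $\A$ is irreducible,
and $\al_y(A)\to\omega(A)1$ weakly as $y$ tends to infinity in a spacelike
direction.\\[3pt]
\textbf{Localized morphisms} A representation $\pi$ of $\A$ is
\emph{localizable} if, for some double cone $\dc$ and all $x$, its restriction
to $\A((\dc+x)')$ is unitarily equivalent to the identity representation. It is
then equivalent to a \emph{morphism localized in} $\dc$, that is, a localizable
unital endomorphism $\rho$ of $\A$ acting trivially on $\A(\dc')$. Such a
$\rho$ is normal on each local algebra, and it maps $\A(\dc_1)$ into itself if
$\dc_1\supset\dc$. The space $(\sigma,\rho)$ of the operators $Y$ with
$Y\sigma(A)=\rho(A)Y$ for all $A\in\A$ consists of local operators. By (A3),
each nonzero projection $E\in(\rho,\rho)$ defines a \emph{subobject}: a
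localized morphism $\sigma$ with an isometry $Y\in(\sigma,\rho)$ such that
$YY^*=E$.\\[3pt]
\textbf{Statistics} Let $u$ be a unitary such that $u^*\rho(\cdot)u$ is
localized in a double cone spacelike to that of $\rho$. The operator
\begin{equation}
\label{eq:eps}
\eps_\rho=u\,\rho(u^*)
\end{equation}
does not depend on $u$ and is a self-adjoint unitary in $(\rho^2,\rho^2)$.
Moreover
\begin{equation}
\label{eq:nat}
X\eps_\rho=\eps_\rho\,\rho(X),\qquad
\eps_\rho\,\rho(Y)Y=\rho(Y)Y\eps_\sigma,\qquad X\in(\rho,\rho),\ Y\in(\sigma,\rho).
\end{equation}
A \emph{left inverse} of $\rho$ is a unital completely positive map
$\phi:\A\to\A$ with $\phi(\rho(A)B\rho(C))=A\phi(B)C$. If $\rho$ is
irreducible, $\phi(\eps_\rho)$ is a scalar $\lambda$ independent of $\phi$.
This is the statistics parameter, and $\rho$ has \emph{finite statistics} if
$\lambda\neq0$.

\section{Stress-energy tensors and charge transport}

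We say what we mean by a stress-energy tensor for the net. We then show that it
acts on the charged operators of any localized morphism.

\subsection{The stress-energy tensor}

For a real test function $F=(F^{\mu\nu})$ with compact support we write
$T(F)=\sum T_{\mu\nu}(F^{\mu\nu})$. A \emph{cutoff} is a real function
$f(x)=g(x^0)h(\vec x)$, written $f=g\otimes h$, with $g\in C_c^\infty(\R)$,
$\int g=1$ and $h\in C_c^\infty(\R^s)$. We put $Q_\nu(f)=T_{0\nu}(f)$ and
$\hat f(p)=\int e^{ipx}f(x)\,dx$.

\begin{df}
\label{df:T}
A \emph{stress-energy tensor} for the net is a translation covariant hermitian
Wightman field $T_{\mu\nu}$, defined on a dense domain containing $\Omega$,
with the following properties.
\begin{itemize}
\item[\emph{(T1)}] It is conserved: $\partial^\mu T_{\mu\nu}=0$. Each $T(F)$ is
essentially self-adjoint, and $e^{iT(F)}\in\A(\dc)$ if $\supp F\subset\dc$.
\item[\emph{(T2)}] It generates the translations. That is, given $g$, a double
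cone $\dc$ and $t_0>0$, one has
\[
e^{itQ_\nu(g\otimes h)}\,A\,e^{-itQ_\nu(g\otimes h)}=\al_{te_\nu}(A),
\qquad A\in\A(\dc),\ |t|\leq t_0,
\]
whenever $h=1$ on a sufficiently large ball.
\item[\emph{(T3)}] Let $\mu$ be the Fourier transform of the two-point function
of $T_{01}$, that is, the tempered measure such that $T_{01}(f)\Omega$ has
spectral measure $|\hat f|^2\mu$. Put
$m(\epsilon)=\mu(\{0<p^0\leq\epsilon\})^{1/2}$. Then
\[
\int_0^1 m(\epsilon)\,\epsilon^{-d/2-2}\,d\epsilon<\infty .
\]
\end{itemize}
\end{df}

Conditions (T1) and (T2) say that $T_{\mu\nu}$ is an observable Noether current
for the translations; compare \cite{Ve} and Section \ref{sec:bounds}. Condition
(T3) holds if $m(\epsilon)=O(\epsilon^\Delta)$ with $\Delta>(d+2)/2$. A tensor
whose two-point function scales canonically at large distances has $\Delta=d$,
which exceeds this threshold exactly when $d\geq3$. If there is a mass gap, $m$
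vanishes near $0$. The threshold itself is the dimension of
$\partial_0\partial_1\varphi$ for a free massless scalar field $\varphi$.

From now on we assume (A1)--(A3) and the existence of a stress-energy tensor.
By (T1), Trotter's formula \cite[Theorem VIII.31]{RS} applies to any sum
$T(F_1)+T(F_2)$. A partition of unity then gives
\begin{equation}
\label{eq:add}
\supp F\subset D_1\cup\cdots\cup D_n\quad\Longrightarrow\quad
e^{iT(F)}\in\big(\A(D_1)\cup\cdots\cup\A(D_n)\big)''
\end{equation}
for any double cones $D_1,\ldots,D_n$.

\subsection{Charge transport}

For a localized morphism $\rho$ and a double cone $\dc$ put
\[
\F_\rho(\dc)=\{V\in\mathfrak{B}(\Hil)\ |\ \rho(A)V=VA\ \text{ for all }A\in\A(\dc')\}.
\]
These are the operators that create the charge of $\rho$ inside $\dc$. By
duality $\F_\rho(\dc)=\A(\dc)$ if $\rho$ is localized in $\dc$. So the union of
all the $\F_\rho(\dc)$ is the set of local operators. We call a cutoff
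$g\otimes h$ \emph{adapted} to a bounded set $S$ if
$\supp g\times\supp(1-h)$ is spacelike separated from $\overline S$.

\begin{prop}
\label{prop:transport}
Let $\rho$ be a localized morphism. There is an action $\tau$ of $\R^d$ on the
local operators such that, for $V\in\F_\rho(\dc)$:
\begin{itemize}
\item[a)] $\tau_x(V)\in\F_\rho(\dc+x)$;
\item[b)] $\tau_{te_\nu}(V)=\rho(W)VW^*$ with $W=e^{itQ_\nu(f)}$, for every
cutoff $f$ adapted to $\dc+[0,t]e_\nu$.
\end{itemize}
\end{prop}

The proof is given in Appendix \ref{app}. The point of b) is that $f$ has to be
adapted only to the path of the charge, which may be far from the region where
$\rho$ is localized. We define
\[
z_\rho(x)=\tau_x(1),\qquad U_\rho(x)=z_\rho(x)U(x),\qquad
\beta_x=\mathrm{Ad}\,U_\rho(x),
\]
and we write $z$ for $z_\rho$ when no confusion can arise.

\begin{cor}
\label{cor:cov}
$U_\rho$ is a continuous unitary representation of $\R^d$. For local $V$ and for
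$Y\in(\sigma,\rho)$ one has
\[
\tau_x(V)=z(x)\al_x(V),\qquad \beta_x\circ\rho=\rho\circ\al_x,\qquad
U_\rho(x)Y=YU_\sigma(x).
\]
\end{cor}
\begin{proof}
Fix $x$ and finitely many local operators. Apply b) and (T2) in the $d$
coordinate directions, with large cutoffs. This gives a local unitary $W$ such
that $z_\rho(x)=\rho(W)W^*$, $z_\sigma(x)=\sigma(W)W^*$, and
$\tau_x(V)=\rho(W)VW^*$, $\al_x(V)=WVW^*$ for each of the given operators $V$.
The first identity follows at once. Taking $V=\rho(A)$ gives
$z(x)\al_x(\rho(A))=\rho(\al_x(A))z(x)$, and taking $V=Y$ gives
$z_\rho(x)\al_x(Y)=Yz_\sigma(x)$. These are the other two identities. Since
$\tau$ is an action,
\begin{equation}
\label{eq:cocycle}
z(x+x')=z(x)\,\al_x(z(x')),
\end{equation}
so $U_\rho$ is a representation. It is continuous along each axis, by b) and
the local normality of $\rho$, and hence continuous.
\end{proof}

Note that if $\rho$ is localized in $\dc_r$, then a) and duality give
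\begin{equation}
\label{eq:zloc}
z(x)\in\A(\dc_{r+a})\qquad\text{for }\ |x^0|+|\vec x|\leq a .
\end{equation}

\section{Finite statistics}

We first bound the low-energy part of vectors created by bilocal operators. We
use this bound to move a charge to infinity, and then we determine the
statistics. The last subsection gives a criterion for (T1) and (T2).

\subsection{An infrared bound}

\begin{lemma}
\label{lem:IR}
Let $Z$ be a bounded self-adjoint operator and let $\Gamma\subset\R^s$ have
finite volume $|\Gamma|$. Assume that $[Z,\al_x(Z)]=0$ whenever
$0\leq x^0\leq1$ and $\vec x\notin\Gamma$. Then
\[
\norm{\Es(\{0<p^0\leq\epsilon\})Z\Omega}^2\leq
c\,(1+|\Gamma|)\,\epsilon^{s-1}\norm{Z}^2,\qquad\epsilon>0,
\]
where $c$ depends only on $s$.
\end{lemma}
\begin{proof}
We may assume $\epsilon\leq1$. If $\nu$ is the spectral measure of $Z\Omega$,
then $\omega([Z,\al_x(Z)])=2i\int\sin(px)\,d\nu(p)$. Multiply this by the
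Gaussian $(\epsilon^2/2\pi)^{s/2}e^{-\epsilon^2|\vec x|^2/2}$ and integrate over
$[0,1]\times\R^s$. The left side vanishes for $\vec x\notin\Gamma$ and is
bounded by $2\norm{Z}^2$. Therefore
\[
\int_{p^0>0}\frac{1-\cos p^0}{p^0}\;e^{-|\vec p|^2/2\epsilon^2}\,d\nu(p)
\leq|\Gamma|\,\epsilon^s\norm{Z}^2 .
\]
The integrand is nonnegative. On $\supp\nu$ we have $|\vec p|\leq p^0$, so the
integrand is at least $e^{-1/2}\epsilon/6$ where $\epsilon/2<p^0\leq\epsilon$.
Hence
\[
\nu(\{\epsilon/2<p^0\leq\epsilon\})\leq10\,|\Gamma|\,\epsilon^{s-1}\norm{Z}^2 .
\]
Replace $\epsilon$ by $2^{-k}\epsilon$ and sum over $k\geq0$. The series
converges because $s\geq2$.
\end{proof}

Now let $\rho$ be localized in $\dc_r$ and let $A=A^*$ and $B$ belong to
$\A(\dc_r)$. For $L\geq L_r:=10(r+1)$ put $y=Le_1$ and
\[
Z(L)=\tau_y(B)^*\,A\,\tau_y(B).
\]
The smallest double cone known to contain this operator has size of order $L$.
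Nevertheless Lemma \ref{lem:IR} applies with a volume that does not depend on
$L$.

\begin{lemma}
\label{lem:bilocal}
Let $\Gamma$ be the union of the three balls of radius $b=2r+2$ centred at $0$
and $\pm\vec y$. Then $[Z(L),\al_x(Z(L))]=0$ for $|x^0|\leq1$ and
$\vec x\notin\Gamma$.
\end{lemma}
\begin{proof}
Let $D$ be a double cone spacelike to $\dc_r$ and to $\dc_r(y)$, and let
$X\in\A(D)$. Then $\rho(X)=X$ commutes with $A$. It also commutes with
$\tau_y(B)$ and its adjoint, because $\tau_y(B)\in\F_\rho(\dc_r(y))$. So $Z(L)$
commutes with $\A(D)$. After a translation,
\[
[\al_x(Z(L)),\A(D)]=0\qquad\text{if }\ D\perp\dc_r(x)\cup\dc_r(x+y).\tag{$*$}
\]
The balls of radius $b$ centred at $\vec x$ and at $\vec x+\vec y$ have disjoint
closures, and they contain neither $0$ nor $\vec y$. As $s\geq2$, their
complement is arcwise connected. So there are points $y_0=0,y_1,\ldots,y_n=y$
at time zero, lying outside both balls, with $|\vec y_{k+1}-\vec y_k|\leq1$.
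The double cones $D_k=\dc_{r+1}(y_k)$ satisfy the condition in $(*)$. By
(\ref{eq:cocycle}) and (\ref{eq:zloc}),
\[
z(y)=w_0w_1\cdots w_{n-1},\qquad w_k=\al_{y_k}\big(z(y_{k+1}-y_k)\big)\in\A(D_k).
\]
Also $A\in\A(D_0)$ and $\al_y(B)\in\A(D_n)$. Hence $\al_x(Z(L))$ commutes with
every factor of $Z(L)=\al_y(B)^*z(y)^*Az(y)\al_y(B)$.
\end{proof}

\subsection{Moving a charge to infinity}

The following estimate is the core of the argument.

\begin{prop}
\label{prop:rate}
For each $r$ there is a function $\delta_r$, with $\delta_r(L)\to0$ as
$L\to\infty$, such that
\[
|\omega(Z(L'))-\omega(Z(L))|\leq\delta_r(L)\,\norm{A}\,\norm{B}^2,
\qquad L'\geq L\geq L_r .
\]
The function $\delta_r$ does not depend on $\rho$, $A$ or $B$.
\end{prop}
\begin{proof}
Fix a cutoff $g\otimes h$ with $\supp g\subset[-\frac18,\frac18]$, with $h=1$ for
$|\vec x|\leq\frac14$ and with $h=0$ for $|\vec x|\geq\frac12$. Put
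\[
f_L(x)=L^{-1}g(x^0/L)\,h((\vec x-\vec y)/L),\qquad Q=Q_1(f_L).
\]
The cutoff $f_L$ is adapted to $\dc_{r+1}(y)$. Its support lies in
$\dc_{3L/4}(y)$, which is spacelike to $\dc_r$. Hence $e^{itQ}$ is fixed by
$\rho$ and commutes with $A$. Proposition \ref{prop:transport}.b, applied to
$V=\tau_y(B)$, gives
\[
\tau_{y+te_1}(B)=e^{itQ}\tau_y(B)e^{-itQ},\qquad
Z(L+t)=e^{itQ}Z(L)e^{-itQ},\qquad |t|\leq1 .
\]
Since $\Omega$ is in the domain of $Q$, the function $\omega(Z(L))$ is
differentiable, and
\begin{equation}
\label{eq:der}
\frac{d}{dL}\,\omega(Z(L))=-2\,\mathrm{Im}\,\langle Q\Omega,Z(L)\Omega\rangle .
\end{equation}
We decompose the scalar product according to the energy. The part with $p^0=0$
is $\langle Q\Omega,\Omega\rangle\,\omega(Z(L))$, which is real and does not
contribute. For $k\in\mathbb{Z}$ let $\Es_k=\Es(\{2^{k-1}<Lp^0\leq2^k\})$. By
Lemmas \ref{lem:IR} and \ref{lem:bilocal},
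\[
\norm{\Es_kZ(L)\Omega}\leq c_r\,(2^k/L)^{(s-1)/2}\norm{A}\norm{B}^2 .
\]
For each $n$ we have $|\hat f_L(p)|\leq c\,L^s(1+L|p^0|)^{-n}$, with $c$
independent of $L$. Hence
\[
\norm{\Es_kQ\Omega}\leq c'L^s(1+2^k)^{-n}\,m(2^k/L).
\]
So the modulus of (\ref{eq:der}) is at most
$2c'c_r\,\kappa(L)\norm{A}\norm{B}^2$, where
\[
\kappa(L)=L^{d/2}\sum_{k\in\mathbb{Z}}2^{k(s-1)/2}(1+2^k)^{-n}\,m(2^k/L).
\]
The substitution $\epsilon=2^k/L$ gives
\[
\int_1^\infty\kappa(L)\,dL=\sum_{k\in\mathbb{Z}}2^{kd}(1+2^k)^{-n}
\int_0^{2^k}m(\epsilon)\,\epsilon^{-d/2-2}\,d\epsilon .
\]
By (T3) the inner integral is bounded for $k\leq0$. For $k>0$ it grows at most
like a power of $2^k$, because $\mu$ is tempered. Thus $\kappa$ is integrable
when $n$ is large, and we take $\delta_r(L)=2c'c_r\int_L^\infty\kappa$.
\end{proof}

\begin{prop}
\label{prop:limit}
Let $\rho$ be a localized morphism. For every $A\in\A$ the limit
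\[
\Phi(A)=\lim_{L\to\infty}\beta_{-Le_1}(A)
\]
exists in the weak operator topology. The map $\Phi$ is unital and completely
positive, and it is normal on each local algebra. Furthermore
\[
\Phi(\A)\subset(\rho,\rho),\qquad\Phi\circ\beta_x=\Phi,\qquad
\Phi(\rho(A))=\omega(A)1 .
\]
\end{prop}
\begin{proof}
We have $\omega(Z(L))=\langle B\Omega,\beta_{-Le_1}(A)B\Omega\rangle$, and $r$
may be taken as large as we like. So by Proposition \ref{prop:rate} the normal
functionals $\langle\Psi,\beta_{-Le_1}(\cdot)\Psi\rangle$ converge \emph{in
norm} on each local algebra, if $\Psi=B\Omega$ with $B$ local. These vectors
are dense, so the same holds for all $\Psi\in\Hil$. This proves that $\Phi$
exists and is locally normal. Complete positivity is clear.

Let $A$ and $X$ be local and let $y=Le_1$. For large $L$,
\[
[\beta_{-y}(A),\rho(X)]=\beta_{-y}\big([A,\al_y(X)]\big)=0,\qquad
\beta_{-y}(\rho(A))=\al_{-y}(A).
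\]
Hence $\Phi(A)\in(\rho,\rho)$ and $\Phi(\rho(A))=\omega(A)1$. Finally
$\Phi(\beta_x(A))=\beta_x(\Phi(A))=\Phi(A)$, since $U_\rho$ commutes with
$(\rho,\rho)$ by Corollary \ref{cor:cov}.
\end{proof}

\subsection{The statistics parameter}

We have not assumed positivity of the energy in charged representations. What
we need of it is a consequence of the normality of $\Phi$.

\begin{lemma}
\label{lem:energy}
Every localized morphism $\rho$ has a subobject $\sigma$ such that the spectrum
of $U_\sigma$ is contained in a translate of $\Vp$.
\end{lemma}
\begin{proof}
Put $G(x)=\Phi(z(x)^*)\in(\rho,\rho)$. This function is weakly continuous, by
(\ref{eq:zloc}) and the local normality of $\Phi$. From (\ref{eq:cocycle}) we
get $\beta_{x'}(z(x-x')^*)=z(x')z(x)^*$, so that
$G(x-x')=\Phi(z(x')z(x)^*)$. Thus $G$ is positive definite and $G(0)=1$. By
Bochner's theorem $G(x)=\int e^{iqx}\,dN(q)$ for a normalized positive measure
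$N$ with values in $(\rho,\rho)$. In particular $N$ commutes with the spectral
measure $\Es_\rho$ of $U_\rho$.

For $y=Le_1$ and $L\to\infty$ we have, weakly,
\[
U_\rho(y)^*U(x)U_\rho(y)=\beta_{-y}(z(x)^*)\,U_\rho(x)\ \longrightarrow\ G(x)U_\rho(x).
\]
The left side has spectrum in $\Vp$ as a function of $x$. By dominated
convergence, so has the limit. Hence the positive measures
$\langle\Psi,dN(q)\,d\Es_\rho(p)\Psi\rangle$ are concentrated on
$\{p+q\in\Vp\}$. Choose a compact set $K$ with $N(K)\neq0$, and a vector $q_0$
with $\Vp-K\subset q_0+\Vp$. Then $N(K)\Es_\rho(\R^d\setminus(q_0+\Vp))=0$. Let
$\sigma$ be the subobject defined by the range projection of $N(K)$. By
Corollary \ref{cor:cov}, $U_\sigma$ is equivalent to the restriction of
$U_\rho$ to this range.
\end{proof}

\begin{prop}
\label{prop:nonzero}
Assume that the spectrum of $U_\rho$ is contained in $q_0+\Vp$. Then $\rho$ has
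a left inverse $\phi$ with $\phi(\eps_\rho)\neq0$.
\end{prop}
\begin{proof}
Let $\rho$ be localized in $\dc_r$. Choose a unit vector $\Psi$ with compact
spectral support for $U_\rho$. This support lies in $q_1-\Vp$ for some $q_1$.
Put $\varphi=\langle\Psi,\Phi(\cdot)\Psi\rangle$, and let
$(\hat\pi,\hat\Hil,\hat\Omega)$ be its GNS construction. By Proposition
\ref{prop:limit}, $\hat\pi$ is normal on each local algebra and
$\varphi\circ\rho=\omega$. So $SA\Omega=\hat\pi(\rho(A))\hat\Omega$ defines an
isometry $S$, with $SA=\hat\pi(\rho(A))S$. The map $\phi=S^*\hat\pi(\cdot)S$
satisfies $\phi(\rho(A)B\rho(C))=A\phi(B)C$. By duality it maps $\A(\dc)$ into
itself for $\dc\supset\dc_r$. Thus $\phi$ is a left inverse, and
$\omega\circ\phi=\varphi$.

\emph{Step 1: the spectrum.} The state $\varphi$ is $\beta$-invariant and
locally normal. So
$\hat U(x)\hat\pi(A)\hat\Omega=\hat\pi(\beta_x(A))\hat\Omega$ defines a
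continuous unitary representation. With $\Psi_L=U_\rho(Le_1)\Psi$ we have
\[
\langle\hat\pi(B)\hat\Omega,\hat U(x)\hat\pi(A)\hat\Omega\rangle
=\lim_{L\to\infty}\langle B\Psi_L,\,U_\rho(x)AU_\rho(x)^*\Psi_L\rangle .
\]
The vectors $\Psi_L$ have the same spectral support as $\Psi$. So each function
on the right has spectrum in $q_0-q_1+\Vp$, and the same is then true of
$\hat U$.

\emph{Step 2: a Reeh-Schlieder property.} Put $\mathcal{M}=\A(\dc_{r+1})$, and
let $\mathcal{L}$ be the closure of $\hat\pi(\A(\dc_{r+2}))\hat\Omega$. By
(\ref{eq:zloc}), $\beta_x(\mathcal{M})\subset\A(\dc_{r+2})$ for small $x$. Let
$\Xi\perp\mathcal{L}$ and $A_1,\ldots,A_n\in\mathcal{M}$. The function
\[
\big\langle\Xi,\hat\pi\big(\beta_{x_1}(A_1)\cdots\beta_{x_n}(A_n)\big)\hat\Omega\big\rangle
=\big\langle\Xi,\hat U(x_1)\hat\pi(A_1)\hat U(x_2-x_1)\cdots\hat\pi(A_n)\hat\Omega\big\rangle
\]
vanishes near the origin. By Step 1 it is the boundary value of a function
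analytic in the forward tube in the variables $x_1,x_2-x_1,\ldots,x_n-x_{n-1}$.
Hence it vanishes identically. Since $\hat\pi$ is locally normal, it follows
that
\begin{equation}
\label{eq:RS}
\hat\pi(\mathcal{R})\hat\Omega\subset\mathcal{L}
\end{equation}
whenever $\mathcal{R}$ is the von Neumann algebra generated by finitely many of
the $\beta_x(\mathcal{M})$.

\emph{Step 3: the transporter lies in such an algebra.} Fix $L\geq2r+2$ and put
$u=z(Le_1)$. By Proposition \ref{prop:transport}.b, $u=\rho(W)W^*$ with
$W=e^{iLQ_1(g\otimes h)}$, where we may take
$\supp g\subset[-\frac18,\frac18]$. Cover the support of $g\otimes h$ by
finitely many double cones $D_k=\dc_{1/4}(x_k)$ with $x_k^0=0$. Let
$\mathcal{R}$ be generated by $\mathcal{M}$ and the $\beta_{x_k}(\mathcal{M})$.
For each $k$,
\[
\rho(\A(D_k))=\beta_{x_k}\big(\rho(\A(\dc_{1/4}))\big)\subset
\beta_{x_k}(\mathcal{M})\subset\mathcal{R}.
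\]
Moreover either $D_k\subset\dc_{r+1}$, or $D_k\perp\dc_r$ and
$\A(D_k)=\rho(\A(D_k))$. In both cases $\A(D_k)\subset\mathcal{R}$. By
(\ref{eq:add}) and the local normality of $\rho$, both $W$ and $\rho(W)$ belong
to $\mathcal{R}$. So does $u^*$.

\emph{Step 4: conclusion.} By (\ref{eq:RS}) the unit vector
$\hat\pi(u^*)\hat\Omega$ lies in $\mathcal{L}$. So there is
$A\in\A(\dc_{r+2})$ with $\varphi(uA)\neq0$. Now $u\in\F_\rho(\dc_r(Le_1))$ and
$\dc_{r+2}\perp\dc_r(Le_1)$, so that $uA=\rho(A)u$. Therefore
\[
0\neq\varphi(\rho(A)u)=\omega(A\phi(u)),
\]
and $\phi(u)\neq0$. The morphism $u^*\rho(\cdot)u$ is localized in
$\dc_r(Le_1)$, so (\ref{eq:eps}) gives $\phi(\eps_\rho)=\phi(u)u^*\neq0$.
\end{proof}

The next lemma is essentially contained in \cite{DHR1}. We include the short
proof.

\begin{lemma}
\label{lem:sub}
If $\phi(\eps_\rho)\neq0$ for some left inverse $\phi$, then $\rho$ has an
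irreducible subobject with finite statistics.
\end{lemma}
\begin{proof}
Write $\eps=\eps_\rho$. The operator $\Lambda=\phi(\eps)$ is a self-adjoint
element of $(\rho,\rho)$. For a projection $E\in(\rho,\rho)$, $\phi(E)$ commutes
with $\A$ and is therefore a scalar. By (\ref{eq:nat}),
$\phi(E\eps)=\Lambda E$. The Schwarz inequality for $\phi$ then gives
$\norm{\Lambda E}^2\leq\phi(E)$.

For a suitable sign and some $a>0$, the spectral projection $P$ of
$\pm\Lambda$ for $[a,\infty)$ is nonzero. Every nonzero projection $E\leq P$ of
$(\rho,\rho)$ has $\phi(E)\geq a^2$. So $P$ dominates at most $a^{-2}$ mutually
orthogonal nonzero projections, and hence dominates a minimal projection $E$.
Let $\sigma$ be the corresponding irreducible subobject, with isometry $Y$.
Then $\phi_\sigma=\phi(Y\cdot Y^*)/\phi(E)$ is a left inverse of $\sigma$. From
(\ref{eq:nat}) and its adjoint we get $E\eps E=\rho(E)\eps\rho(E)$, and so
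\[
Y\eps_\sigma Y^*=\rho(Y^*)E\eps E\rho(Y)=\rho(Y^*)\eps\rho(Y).
\]
Thus $\phi_\sigma(\eps_\sigma)=Y^*\Lambda Y/\phi(E)$. This is nonzero, since
$\pm Y^*\Lambda Y\geq a$.
\end{proof}

\begin{teo}
\label{teo:main}
Let a net over Minkowski space of dimension $d\geq3$ satisfy \emph{(A1)--(A3)}
and have a stress-energy tensor in the sense of Definition \ref{df:T}. Then
every localizable representation is a direct sum of irreducible localizable
representations with finite statistics. In particular no sector has infinite
statistics.
\end{teo}
\begin{proof}
We may assume that the representation is a localized morphism $\rho$. By Lemma
\ref{lem:energy}, Proposition \ref{prop:nonzero} and Lemma \ref{lem:sub}, every
localized morphism has an irreducible subobject with finite statistics. Choose
a maximal family of mutually orthogonal minimal projections
$E_i\in(\rho,\rho)$ whose subobjects have finite statistics. If
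$1-\sum_iE_i$ were nonzero, the subobject it defines would supply a further
projection of this kind. Hence $\sum_iE_i=1$.
\end{proof}

Sectors with finite statistics have conjugates \cite{DHR2,DR}, and all of them
occur in the vacuum representation of the canonical field algebra \cite{DR}.
Together with Corollary \ref{cor:cov}, this gives

\begin{cor}
Under the hypotheses of Theorem \ref{teo:main}, every irreducible localizable
representation is translation covariant, obeys para-Bose or para-Fermi
statistics of finite order, and has a conjugate. The equivalence classes of
these representations are in one-to-one correspondence with those of the
irreducible representations of the compact Doplicher-Roberts gauge group.
\end{cor}

\subsection{The case of fields with linear energy bounds}
\label{sec:bounds}

In Definition \ref{df:T} the Ward identity is stated in exponentiated form.
Under a familiar regularity condition it follows from the infinitesimal one.
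Write $U(te_\nu)=e^{itP_\nu}$ and $H=P_0$.

\begin{prop}
Let $T_{\mu\nu}$ be a conserved, translation covariant, hermitian Wightman field
on $C^\infty(H)$. Assume that each $T(F)(1+H)^{-1}$ is bounded, and that the
closure of $T(F)$ is affiliated with $\A(\dc)$ if $\supp F\subset\dc$. Assume
also that, given $g$ and $\dc$, one has $[Q_\nu(g\otimes h),A]=[P_\nu,A]$ as
forms on $C^\infty(H)$ for all $A\in\A(\dc)$, whenever $h=1$ on a sufficiently
large ball. Then \emph{(T1)} and \emph{(T2)} hold.
\end{prop}
\begin{proof}
The commutator $i[H,T(F)]=-T(\partial_0F)$ obeys the same kind of bound as
$T(F)$. By Nelson's commutator theorem \cite[Theorem X.37]{RS}, $T(F)$ is
essentially self-adjoint, which gives (T1). Moreover $e^{itT(F)}$ leaves the
domain of $H$ invariant \cite{Fro}, and the form identity extends to this domain
by continuity. Let $A\in\A(\dc)$, and choose $Q=Q_\nu(g\otimes h)$ so that the
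form identity holds for a double cone containing $\dc+[-t_0,t_0]e_\nu$. For
$\Psi$ in the domain of $H$, the function
$\langle e^{itQ}\Psi,\al_{te_\nu}(A)e^{itQ}\Psi\rangle$ then has vanishing
derivative for $|t|\leq t_0$. This is (T2).
\end{proof}

\begin{oss}
The bound in Proposition \ref{prop:rate} is the same for all morphisms
localized in $\dc_r$. If $m(\epsilon)=O(\epsilon^\Delta)$, the proof gives
$\delta_r(L)=O(L^{-\eta})$ with $\eta=\Delta-(d+2)/2$. For a canonically scaling
tensor $\eta=(d-2)/2$. This exponent vanishes for $d=2$, where the examples of
\cite{Fre2,Car} occur.
\end{oss}

\appendix
\numberwithin{equation}{section}
\section{Proof of Proposition \ref{prop:transport}}
\label{app}

For a local unitary $W$ and a local operator $V$ write
$W\cdot V=\rho(W)VW^*$. This is an action of the group of local unitaries. Since
$\rho$ is locally normal, $W\cdot V$ depends strongly continuously on $W$, as
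long as $W$ stays in a fixed local algebra. We shall use two consequences of
(\ref{eq:add}).
\begin{itemize}
\item[(i)] Suppose that $\supp F$ is covered by double cones $D_1,\ldots,D_n$,
and that $\rho(A)V=VA$ for all $A\in\A(D_k)$ and all $k$. Then
$e^{iT(F)}\cdot V=V$. Indeed, by normality the relation extends to the von
Neumann algebra generated by the $\A(D_k)$.
\item[(ii)] If $\supp F_1\perp\supp F_2$, then $e^{iT(F_1)}$ and $e^{iT(F_2)}$
commute. By Trotter's formula their product is $e^{iT(F_1+F_2)}$.
\end{itemize}

Fix $V\in\F_\rho(\dc)$, an index $\nu$ and $t\in\R$. Write $e=e_\nu$, $Q=Q_\nu$
and $S=\dc+[0,t]e$. Fix also $g'\in C_c^\infty(\R)$ with integral one. We call
$f'=g'\otimes h'$ \emph{large} if $h'=1$ on a sufficiently large ball, and we
put
\[
V_a=e^{iaQ(f')}\cdot V,\qquad a\in[0,t].
\]

\begin{lemma}
\label{lem:A1}
Let $D$ be a double cone. If $f'$ is large, depending on $D$ and $t$, then
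$\rho(A)V_a=V_aA$ for all $A\in\A(D)$ and all $a\in[0,t]$ such that
$D\perp\dc+ae$.
\end{lemma}
\begin{proof}
Put $W=e^{iaQ(f')}$. By (T2), $W^*AW=\al_{-ae}(A)\in\A(\dc')$. Hence
\[
\rho(A)V_a=\rho(W)\rho(W^*AW)VW^*=\rho(W)VW^*A=V_aA.\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:A2}
Let $f=g\otimes h$ be adapted to $S$. If $f'$ is large, depending on $f$, then
$e^{itQ(f)}\cdot V=V_t$.
\end{lemma}
\begin{proof}
Choose $k\in C_c^\infty(\R^s)$ equal to $1$ on a ball containing $\supp h$. Take
this ball so large that $\supp g\times\supp(1-k)$ is spacelike to
$\overline S\cup\supp f$. Let $h'=1$ on a ball containing $\supp k$, and write
\[
Q(f')=Q(f)+\underbrace{Q\big(g\otimes k(1-h)\big)}_{T(F_1)}
+\underbrace{Q\big(g\otimes h'(1-k)\big)+Q\big((g'-g)\otimes h'\big)}_{T(F_2)} .
\]
The support of $F_1$ is spacelike to $\overline S$, because $f$ is adapted to
$S$. The function $g'-g$ is the derivative of some $\gamma\in C_c^\infty(\R)$.
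By the conservation law, the last term is therefore a linear combination of the
operators $T_{j\nu}(\gamma\otimes\partial_jh')$, $j=1,\ldots,s$. So, if $f'$ is
large, $F_2$ can be chosen with support spacelike to $\overline S\cup\supp f$.

We now compute the action on $V$ of the unitary group generated by
\[
Q(f)+T(F_2)=Q(f')-T(F_1)
\]
in two ways. By (ii) and (i), the left side gives
\[
e^{itQ(f)}\cdot\big(e^{itT(F_2)}\cdot V\big)=e^{itQ(f)}\cdot V .
\]
By Trotter's formula, the right side gives
\[
\lim_{n\to\infty}\big(e^{i\frac tnQ(f')}e^{-i\frac tnT(F_1)}\big)^n\cdot V .
\]
Cover $\supp F_1$ by finitely many double cones spacelike to $S$. They do not
depend on $f'$, so we may take $f'$ large enough for Lemma \ref{lem:A1} to apply
to all of them. By (i), each factor $e^{-i\frac tnT(F_1)}$ then fixes every
$V_a$ with $a\in[0,t]$. So each term of the sequence equals $V_t$.
\end{proof}

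Any two cutoffs adapted to $S$ can be compared with the same large $f'$. Hence
\[
\tau^\nu_t(V):=e^{itQ_\nu(f)}\cdot V
\]
does not depend on the adapted cutoff $f$, nor on the double cone $\dc$ for
which $V\in\F_\rho(\dc)$. Given $D\perp\dc+te_\nu$, we may take $f$ large and
apply Lemma \ref{lem:A1}. This shows that
$\tau^\nu_t(V)\in\F_\rho(\dc+te_\nu)$. Using one large cutoff for both steps we
also obtain $\tau^\nu_t\tau^\nu_{t'}=\tau^\nu_{t+t'}$.

It remains to show that these one-parameter groups commute. Let $f$ be adapted
to $\dc+[0,t]e_\nu$ and put $W=e^{itQ_\nu(f)}$. Let $W'=e^{it'Q_\mu(f')}$ with
$f'$ large. By (T2), $W'WW'^*=\al_{t'e_\mu}(W)$. By covariance this operator is
$e^{itQ_\nu(f_1)}$, where $f_1$ is the translate of $f$ by $t'e_\mu$, and $f_1$
is adapted to $\dc+t'e_\mu+[0,t]e_\nu$. Therefore
\[
\tau^\mu_{t'}\tau^\nu_t(V)=W'W\cdot V=e^{itQ_\nu(f_1)}\cdot(W'\cdot V)
=\tau^\nu_t\tau^\mu_{t'}(V).
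\]
Thus $\tau_x=\tau^0_{x^0}\tau^1_{x^1}\cdots\tau^s_{x^s}$ is an action of $\R^d$
with the properties a) and b). \qed

\end{document}
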